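\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iprod}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{examp}[thm]{Example}

\begin{document}

\title[Cones without hyperbolic lifts]{Convex semialgebraic cones without
hyperbolic or negative-curvature lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barriers with negative curvature, such as those of hyperbolicity cones, are the
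basis of long-step interior-point theory beyond symmetric cones. We show that
this theory does not reach all convex semialgebraic cones, even when auxiliary
variables are allowed. The cone of moments of even degree $d$ in $m$ variables
is a projection of a section of a hyperbolicity cone only in Hilbert's cases
$m=1$, $d=2$, and $(m,d)=(2,4)$. In every other case it has no lift to any cone
that has a barrier with negative curvature and is definable in an o-minimal
structure. Adding exponential and power cones does not help. The same holds for
nonnegative quartics in nine variables and for separable states on
$\C^4\otimes\C^4$. This extends Scheiderer's disproof of the Helton--Nie
conjecture from semidefinite programming to hyperbolic programming.
\end{abstract}

\maketitle

\section{Introduction}

Interior-point algorithms solve conic problems
\begin{equation}\tag{P}\label{e-P}
\begin{array}{ll}
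\mbox{minimize} & \iprod{c}{x}\\
\mbox{subject to} & A(x)=b,\quad x\in K,
\end{array}
\end{equation}
by means of a logarithmically homogeneous self-concordant barrier $F$ for the
cone $K$ \cite{NN}. What can be proved about long steps depends on the barrier.
The key property is \emph{negative curvature}, which says that the Hessian
$F''(x)$ decreases when $x$ moves in any direction of $K$. It holds for the
self-scaled barriers of symmetric cones \cite{NT97} and for the standard
barriers of hyperbolicity cones \cite{Guler}. Nesterov and Tun\c{c}el
\cite{NT16} used it to obtain superlinear convergence. Dahl, Tun\c{c}el, and
Vandenberghe \cite{DTV} showed that it bounds the complexity measure of the
integral scaling of \cite{MT} by $4/3$, and deduced the best known iteration
bound for a family of primal--dual algorithms. Both \cite{NT16} and \cite{DTV}
ask whether every convex cone has a barrier with negative curvature.

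To apply these results one needs less than a barrier for the given cone. A
constraint $x\in C$ can be put in the form \eqref{e-P} as soon as
\[
 C=\pi(K\cap\cL)
\]
for a linear map $\pi$ and a subspace $\cL$. This is called a \emph{lift} of $C$
to $K$, and it is how conic models are built in practice. A cone without a good
barrier may have a very simple lift (Example~\ref{ex-stadium}). The reach of the
theory is therefore decided by a different question. \emph{Does every convex
semialgebraic cone have a lift to a hyperbolicity cone, or at least to a cone
with a negative-curvature barrier?}

The state of knowledge can be summarized as follows.
\begin{itemize}
\item For semidefinite cones the question was raised by Nemirovski \cite{Nem},
and Helton and Nie \cite{HN} conjectured a positive answer. Scheiderer
\cite{Sch} disproved the conjecture. He showed that the cone of nonnegative
polynomials, and hence its dual, has a semidefinite lift only in the cases where
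nonnegative polynomials are sums of squares. Further counterexamples are the
separable states \cite{Faw} and the copositive matrices \cite{BKT}.
\item These proofs extract sums of squares from a semidefinite lift. They do not
apply to hyperbolicity cones, which can certify the nonnegativity of polynomials
that are not sums of squares \cite{Sau19}. The generalized Lax conjecture would
have reduced the hyperbolic question to the semidefinite one, but a recent
preprint gives a counterexample to it \cite{OAI}.
\item Saunderson \cite{Sau20} ruled out lifts to products of cones with short
chains of faces. This covers products of hyperbolicity cones of small degree,
but not a single cone of arbitrarily large degree. To our knowledge, no convex
semialgebraic set without a hyperbolic lift was known. See \cite{FGPST} for a
survey of lifts.
\end{itemize}

We answer the question in the negative. Let $P_{m,d}$ be the cone of nonnegative
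polynomials on $\R^m$ of degree at most $d$, where $d$ is even. Its dual
$M_{m,d}$ is the \emph{moment cone}.
\begin{itemize}
\item In Section~\ref{s-lifts} we prove that $M_{m,d}$ has a hyperbolic lift if
and only if $m=1$, $d=2$, or $(m,d)=(2,4)$ (Theorem~\ref{t-main}). In all other
cases it has no lift to any definable cone with a negative-curvature barrier,
whatever the dimension and the barrier parameter. This remains true if one adds
any finite number of definable three-dimensional cones, such as exponential and
power cones. Here \emph{definable} is a tameness condition, recalled in
Section~\ref{s-def}, which all semialgebraic cones satisfy.
\item In Section~\ref{s-other} we obtain the same conclusion for $P_{m,d}$ with
$m\ge9$ and $d\ge4$, for the separable states on $\C^4\otimes\C^4$, and for a
family of compact convex sets.
\end{itemize}

The proof has three parts. Section~\ref{s-obstruction} shows that negative
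curvature forbids a certain square-root law among three points of a cone.
Section~\ref{s-ten} finds this law in the moment cones $M_{3,4}$ and $M_{2,6}$.
Section~\ref{s-lifts} shows that a lift of a moment cone, viewed at a small
scale, yields an almost exact \emph{linear} embedding of the moment cone, so the
law is passed on to the lifting cone. The idea of choosing a smooth section of a
lift and dilating it about a generic point is due to Scheiderer \cite{Sch}; see
also \cite{Faw}. We use it to construct linear maps instead of sums of squares.
Section~\ref{s-concl} lists the problems that remain open.

\section{Barriers, lifts, and moment cones}

A convex cone is \emph{regular} if it is closed and pointed and has nonempty
interior. We write $C^*$ for the dual of a cone $C$, and $\SS^n_+$ for the cone
of positive semidefinite matrices of order $n$.

\subsection{Barriers and negative curvature}
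Let $F$ be a $\vartheta$-logarithmically homogeneous self-concordant barrier
($\vartheta$-LHSCB) for a regular cone $K$, in the sense of \cite{NN}. In
particular, $F$ is of class $\mathcal C^3$ on $\inte(K)$. When the point
$x\in\inte(K)$ is understood, we write $F'[h]$, $F''[h,k]$, and $F'''[h,k,l]$
for the derivatives at $x$, and $\|h\|_x:=F''[h,h]^{1/2}$. Logarithmic
homogeneity gives
\begin{equation}\label{e-hom}
 F'[x]=-\vartheta,\qquad F''[x,h]=-F'[h],\qquad F'''[x,h,k]=-2F''[h,k].
\end{equation}
For $v\in K$, let $\sigma_x(v):=\min\{t\ge0: tx-v\in K\}$. Then
\begin{equation}\label{e-gauge}
 \sigma_x(v)\le\|v\|_x\le -F'[v]\le\vartheta\,\sigma_x(v).
\end{equation}
The first inequality holds because the unit Dikin ellipsoid lies in $K$. The
second is \cite[Corollary 2.3.1]{NN}. The third follows by applying
$-F'(x)\in K^*$ to $\sigma_x(v)x-v$.

The barrier has \emph{negative curvature} if
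\begin{equation}\label{e-nc}
 F'''[u,h,h]\le0\qquad\mbox{for all $x\in\inte(K)$, $u\in K$, and all $h$.}
\end{equation}
This is the differential form of \cite[Definition 3.1]{DTV}. The property is
preserved by direct sums.

A homogeneous polynomial $p$ is \emph{hyperbolic} with respect to a vector
$\bar x$ if $p(\bar x)>0$ and $t\mapsto p(t\bar x-x)$ has only real roots for
every $x$. The points $x$ for which all these roots are nonnegative form the
\emph{hyperbolicity cone} of $p$. If this cone is regular, then $-\ln p$ is a
$(\deg p)$-LHSCB for it with negative curvature \cite{Guler}. The cone $\SS^n_+$
is the case $p=\det$.

\subsection{Definable cones and lifts}\label{s-def}
We call a set \emph{definable} if it belongs to some o-minimal structure on the
real field \cite{vdD}. All semialgebraic sets are definable. By Wilkie's theorem
\cite{Wil}, so are all sets described by finitely many polynomials,
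exponentials, logarithms, and real powers. We use only the following consequence
of definable choice and smooth cell decomposition
\cite[Chapters 6 and 7]{vdD}.

\begin{lem}\label{l-section}
Let $S\subseteq\R^m\oplus\R^n$ be a definable set whose projection to $\R^m$
contains an open ball $U$. For every $k$, there is a $\mathcal C^k$ map, defined
on an open ball inside $U$, whose graph lies in $S$.
\end{lem}

\begin{dfn}\label{d-adm}
A cone $K=K_0\oplus K_1\oplus\cdots\oplus K_r$ is \emph{admissible} if it is
definable, $K_0$ is a regular cone that has an LHSCB with negative curvature,
and $K_1,\ldots,K_r$ are closed convex cones in $\R^3$. A lift to an admissible
cone is an \emph{admissible lift}.
\end{dfn}

The barrier itself need not be definable, and $r=0$ is allowed. Every finite
direct sum of regular hyperbolicity cones, exponential cones, and power cones is
admissible. Free variables add nothing, since they are differences of
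nonnegative variables. A hyperbolicity cone is the direct sum of a subspace and
a regular hyperbolicity cone. Hence a cone with a hyperbolic lift has an
admissible lift.

\subsection{Moment cones}
Let $\R[\xi]_d$ be the space of polynomials of degree at most $d$ in
$\xi\in\R^m$, and let $f^{[k]}$ be the homogeneous part of $f$ of degree $k$. We
write $z(f)$ for the value of $z\in\R[\xi]_d^*$ at $f$, and we apply $z$ to
vector-valued polynomials coordinatewise. Let $\delta_\xi$ denote evaluation at
$\xi$.

The moment cone $M_{m,d}=P_{m,d}^*$ is regular and semialgebraic. It is the
closure of the convex cone generated by the functionals $\delta_\xi$. Hence each
of its \emph{interior} points is a finite positive combination of them.

By Hilbert's theorem \cite{Hil}, every element of $P_{m,d}$ is a sum of squares
when $m=1$, $d=2$, or $(m,d)=(2,4)$. We call these the \emph{Hilbert cases}. In
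them, $M_{m,d}$ is defined by positive semidefiniteness of the moment matrix.
For any $d\geq 2$, we denote the moment matrix of order one by
\[
 Q(z):=z\big((1,\xi)(1,\xi)^\top\big)\in\SS^{m+1}.
\]
It is positive definite exactly when the restriction of $z$ to $\R[\xi]_2$ lies
in $\inte(M_{m,2})$.

\section{An obstruction to negative curvature}\label{s-obstruction}

Consider the curve $x(\rho)=e^{-\rho}a+e^{\rho}b$, where $a,b\in K$. In the
nonnegative orthant, $\sigma_{x(\rho)}(v)$ is the maximum of finitely many
functions $v_i/(e^{-\rho}a_i+e^\rho b_i)$, so it cannot stay nearly constant for
long. We show that negative curvature alone forces this behavior.

\begin{thm}\label{t-obstruction}
Let $K$ be a regular cone that has a $\vartheta$-LHSCB with negative curvature.
Let $a,b,v\in K$ and $c\ge1$, and suppose that
\begin{equation}\label{e-law}
 c\,(e^{-j}a+e^jb)-v\in K,\qquad c^{-1}(e^{-j}a+e^jb)-v\notin K
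\end{equation}
for $j=0,1,\ldots,J$. Then $J\le500\,c^4\vartheta^3$.
\end{thm}

\begin{proof}
Since $K$ is closed, \eqref{e-law} remains true when a small interior vector is
added to $a$. So we may assume that $a\in\inte(K)$, and also that $J\ge1$. For
$\rho\in[0,J]$ put
\[
 A:=e^{-\rho}a,\qquad B:=e^\rho b,\qquad x:=A+B.
\]
All derivatives of $F$ are taken at $x$, and dots denote derivatives in $\rho$.
We have $\dot x=B-A$ and $\ddot x=x$. Every symmetric bilinear form $\beta$
satisfies
\begin{equation}\label{e-polar}
 \beta(\dot x,\dot x)=\beta(x,x)-4\beta(A,B).
\end{equation}

We first show that $\omega:=F''[A,B]$ is small on average. By \eqref{e-hom},
\[
 2\omega=-F'''[B,A,A]-F'''[A,B,B].
\]
Both terms on the right are nonnegative by \eqref{e-nc}, so
\begin{equation}\label{e-omega}
 0\le-F'''[A,B,B]\le2\omega.
\end{equation}
Let $\phi(\rho):=F(x)$. Equations \eqref{e-hom} and \eqref{e-polar} give
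$\ddot\phi=F''[\dot x,\dot x]+F'[x]=-4\omega$. Moreover
$|\dot\phi|=|F'[B]-F'[A]|\le\vartheta$, because $F'[A]$ and $F'[B]$ are
nonpositive and sum to $-\vartheta$. Therefore
\begin{equation}\label{e-budget}
 \int_0^J\omega\,d\rho\le\frac\vartheta2 .
\end{equation}

Now let $\Gamma(\rho):=-F'[v]$. Since
$\|\dot x\|_x^2=\vartheta-4\omega\le\vartheta$, inequality \eqref{e-gauge} gives
\[
 |\dot\Gamma|=|F''[\dot x,v]|\le\sqrt\vartheta\,\Gamma.
\]
By \eqref{e-hom} and \eqref{e-polar},
\[
 \ddot\Gamma=-F'''[\dot x,\dot x,v]-F''[x,v]=\Gamma+4F'''[A,B,v].
\]
The forms $-F'''[A,\cdot,\cdot]$ and $-F'''[B,\cdot,\cdot]$ are positive
semidefinite, and their sum is $2F''$. Applying the Cauchy--Schwarz inequality
to the first one, and using \eqref{e-omega} and \eqref{e-gauge}, we get
\[
 F'''[A,B,v]^2\le F'''[A,B,B]\,F'''[A,v,v]\le 2\omega\cdot2\|v\|_x^2
 \le4\omega\Gamma^2 .
\]
Thus $\Gamma\le\ddot\Gamma+8\sqrt\omega\,\Gamma$. Let $\Gamma_{\min}$ and
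$\Gamma_{\max}$ be the extreme values of $\Gamma$ on $[0,J]$. Integrating and
using \eqref{e-budget}, we find
\[
 J\,\Gamma_{\min}\le\Gamma_{\max}\Big(2\sqrt\vartheta+8\sqrt{J\vartheta/2}\Big)
 \le8\sqrt{J\vartheta}\;\Gamma_{\max}.
\]

Finally, \eqref{e-law} implies $c^{-1}\le\sigma_{x(j)}(v)\le c$. If
$|\rho-j|\le1/2$, then $x(\rho)$ lies between $e^{-1/2}x(j)$ and $e^{1/2}x(j)$
in the order of $K$. So \eqref{e-gauge} gives
$\Gamma_{\max}/\Gamma_{\min}\le e\,c^2\vartheta$, and hence
$J\le64e^2c^4\vartheta^3\le500\,c^4\vartheta^3$.
\end{proof}

For most cones this obstruction can be removed by lifting.

\begin{examp}\label{ex-stadium}
Let $C:=\{x\in\R^3: x_2,x_3\ge0,\ x_1\le\sqrt{x_2x_3}\}$. The vectors
$a=(0,1,0)$, $b=(0,0,1)$, and $v=(-1,0,0)$ satisfy \eqref{e-law} with $c=2$ for
every $j$. Yet $C$ has the second-order cone lift $x_1\le s$, $s^2\le x_2x_3$,
$x_2,x_3\ge0$.
\end{examp}

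\section{Two configurations of ten points}\label{s-ten}

We now show that \eqref{e-law} holds for all $j$ in the two smallest moment
cones outside the Hilbert cases. The construction follows the tradition, begun
in \cite{Hil}, of studying nonnegative polynomials with prescribed zeros. The
quartic $g$ below is a relative of the Choi--Lam form \cite{CL}.

\begin{prop}\label{p-ten}
Let $(m,d)=(3,4)$ or $(2,6)$. There are $\alpha\in\inte(M_{m,d})$,
$\beta,\nu\in M_{m,d}$, polynomials $f_\eta\in P_{m,d}$ for $\eta\ge0$, and a
constant $c\ge1$, such that for every $j\ge0$ the functionals
\begin{equation}\label{e-z}
 z_j^\pm:=c^{\pm1}(e^{-j}\alpha+e^j\beta)-\nu
\end{equation}
satisfy $z_j^+\in\inte(M_{m,d})$ and $z_j^-(f_{e^{-j}})<0$.
\end{prop}

\begin{proof}
Let $\alpha$ be any interior point of $M_{m,d}$, let $\nu$ be the average over
the unit sphere of $\R^m$, and let $q:=|\xi|^2-1$. We will construct
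$\beta\in M_{m,d}$, $g\in\R[\xi]_d$, and $h\in P_{m,d}$ with the following
properties.
\begin{enumerate}
\item[(a)] There is a constant $c_1$ such that
$\nu(f)\le c_1\sqrt{\alpha(f)\beta(f)}$ for all $f\in P_{m,d}$.
\item[(b)] The polynomial $f_\eta:=q^2+\eta g+\eta^2h$ is nonnegative for all
$\eta\ge0$. Moreover, $\beta(q^2)=\beta(g)=0$ and $\nu(g)>0$.
\end{enumerate}
These properties suffice. By (a), the functional
$c_1(e^{-j}\alpha+e^j\beta)-\nu$ lies in $M_{m,d}$, so $z_j^+$ is interior when
$c>c_1$. By (b), for $\eta=e^{-j}\le1$ we have
\[
 (\eta\alpha+\eta^{-1}\beta)(f_\eta)=\eta\,\big(\alpha(f_\eta)+\beta(h)\big)
 \le c_2\eta,\qquad \nu(f_\eta)\ge\eta\,\nu(g),
\]
with $c_2$ independent of $j$. So $z_j^-(f_\eta)<0$ when $c>c_2/\nu(g)$.

To prove (a) we use two facts. First, the coefficients of $f\in P_{m,d}$ are
$O(\alpha(f))$, because $\alpha$ is interior. Second, a nonnegative univariate
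polynomial $\varphi$ of degree at most $d$, with coefficients at most $N$ in
absolute value, satisfies the Glaeser-type inequality
\begin{equation}\label{e-glaeser}
 |\varphi'(0)|\le(d+1)\sqrt{N\varphi(0)} .
\end{equation}
This is clear if $\varphi(0)=0$. Otherwise, take $s=\pm\sqrt{\varphi(0)/N}$ in
the inequality $0\le\varphi(0)+s\varphi'(0)+dNs^2$, which holds for $|s|\le1$.

\smallskip\noindent\emph{Quartics in three variables.}
Let $\beta_1$ be the average over the six points $\pm e_i$. Let $\beta_2$ be the
average over the four points $(\pm1,\pm1,\pm1)/\sqrt3$ whose coordinates have
positive product. Set $\beta:=\beta_1+\beta_2$.

The functionals $\nu$, $\beta_1$, and $\beta_2$ agree in degree at most two. All
three vanish on every monomial of degree at most four that has an odd exponent,
with the single exception that $\beta_2(\xi_1\xi_2\xi_3)\ne0$. Their values are
$\frac15,\frac13,\frac19$ on $\xi_i^4$, and $\frac1{15},0,\frac19$ on
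$\xi_i^2\xi_j^2$ for $i\ne j$. Hence every quartic $f$ satisfies
\[
 \nu(f)=\tfrac25\beta_1(f)+\tfrac35\beta_2(f)-\tfrac35\beta_2(f^{[3]}).
\]
Since $4f-\iprod{\xi}{\nabla f}=4f^{[0]}+3f^{[1]}+2f^{[2]}+f^{[3]}$, we also
have
\[
 \beta_2(f^{[3]})=(\beta_2-\beta_1)\big(4f-\iprod{\xi}{\nabla f}\big).
\]
So $\nu(f)$ is a fixed linear combination of the values and radial derivatives
of $f$ at the ten points. Let $f$ be nonnegative and let $p$ be one of these
points. The value $f(p)$ is both $O(\alpha(f))$ and $O(\beta(f))$. Thus the
value is $O(\sqrt{\alpha(f)\beta(f)})$, and so is the radial derivative, by
\eqref{e-glaeser} applied to $\varphi(s)=f((1+s)p)$. This proves (a).

For (b), take $h:=1$ and
\begin{equation}\label{e-g}
 g:=\xi_1^2\xi_2^2+\xi_1^2\xi_3^2+\xi_2^2\xi_3^2-\sqrt3\,\xi_1\xi_2\xi_3 .
\end{equation}
Both $q$ and $g$ vanish at the ten points, and $\nu(g)=1/5$. The inequality
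$(u_1+u_2+u_3)^2\ge3(u_1u_2+u_1u_3+u_2u_3)$, applied to the first three terms of
$g$, gives
\[
 g\ge\sqrt3\,|\xi_1\xi_2\xi_3|\,(|\xi|-1).
\]
The right-hand side is nonnegative for $|\xi|\ge1$, and at least $-|q|/3$ for
$|\xi|\le1$. Therefore $f_\eta\ge q^2-\eta|q|+\eta^2\ge0$.

\smallskip\noindent\emph{Sextics in two variables.}
Let $\beta_0$ be the average over the fifth roots of unity in $\R^2=\C$, and set
\[
 \beta(f):=\beta_0(f)+\beta_0(f^{[6]}).
\]
The second term corresponds to five points at infinity. It lies in $M_{2,6}$
because $f\ge0$ implies $f^{[6]}\ge0$.

On the unit circle, only the part $f^{[5]}$ of a sextic contains a nonzero
frequency divisible by five, and $\nu(f^{[5]})=0$. Hence
\[
 \nu(f)=\beta_0(f)-\beta_0(f^{[5]}).
\]
For nonnegative $f$ and a fifth root of unity $p$, the polynomial
$\varphi(s)=s^6f(p/s)$ is nonnegative, with $\varphi(0)=f^{[6]}(p)$ and
$\varphi'(0)=f^{[5]}(p)$. Now (a) follows from \eqref{e-glaeser} as before.

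For (b), take $g:=1-\operatorname{Re}(\xi_1+i\xi_2)^5$ and $h:=7|\xi|^6$. The
polynomials $q^2$ and $g$ vanish at the fifth roots of unity and have degree
less than six, so $\beta$ annihilates them. Also $\nu(g)=1$. Finally,
$g\ge1-|\xi|^5\ge-5|q|\,|\xi|^3$, so
\[
 f_\eta\ge q^2-5\eta|q|\,|\xi|^3+7\eta^2|\xi|^6\ge0 .\qedhere
\]
\end{proof}

Geometrically, $\nu$ belongs to every exposed face of $M_{m,d}$ that contains
$\beta$, but not to the smallest face that contains $\beta$. Since hyperbolicity
cones are facially exposed \cite{Ren}, these moment cones are not themselves
hyperbolicity cones. Example~\ref{ex-stadium} shows that such an argument says
nothing about lifts by itself.

\section{Lifts of moment cones}\label{s-lifts}

\subsection{From lifts to linear maps}
What distinguishes moment cones from Example~\ref{ex-stadium} is that the same
pattern occurs near every point and at every scale. The next definition records
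this.

\begin{dfn}\label{d-rep}
A convex cone $C$ \emph{reproduces} a set $\cF\subseteq\R[\xi]_d$ if there are
an open ball $U\subseteq\R^m$ and a polynomial map $w$ with $w(U)\subseteq C$
that have the following property. For every $f\in\cF$ and $y\in U$, there is a
bounded family of functionals $\ell_\eps\in C^*$, $0<\eps<1$, such that
\begin{equation}\label{e-rep}
 \iprod{\ell_\eps}{w(y+\eps\xi)}=\eps^df(\xi)\qquad\mbox{for all }\xi\in\R^m .
\end{equation}
\end{dfn}

\begin{prop}\label{p-transfer}
Let $d\ge4$ be even. Suppose that $C$ reproduces $\cF\subseteq\R[\xi]_d$ and has
a lift to an admissible cone $K=K_0\oplus\cdots\oplus K_r$. Put
$K':=K_0\oplus\SS^{m+1}_+$. Then there are linear maps $\Lambda_\eps$ from
$\R[\xi]_d^*$ to the span of $K'$ with the following properties.
\begin{enumerate}
\item If $z\in\inte(M_{m,d})$, then $\Lambda_\eps z\in K'$ for all sufficiently
small $\eps>0$.
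\item If $z(f)<0$ for some $f\in\cF$, then $\Lambda_\eps z\notin K'$ for all
sufficiently small $\eps>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $C=\pi(K\cap\cL)$, and let $U$ and $w$ be as in Definition~\ref{d-rep}. By
Lemma~\ref{l-section}, after shrinking $U$ there is a $\mathcal C^{d+1}$ map
\[
 a=(a_0,\ldots,a_r):U\to K\cap\cL\qquad\mbox{with}\qquad\pi a(x)=w(x).
\]

\emph{Step 1: choice of a base point.}
Fix $i\ge1$. Let $V_k(x)\subseteq\R^3$ be the span of the partial derivatives of
$a_i$ at $x$ of order at most $k$. The dimension of $V_k(x)$ is lower
semicontinuous in $x$. So, after shrinking the ball $U$, we may assume that it
is constant for $k=0,\ldots,3$. Either $a_i=0$ on $U$, or
$1\le\dim V_0\le\cdots\le\dim V_3\le3$. In both cases $V_k=V_{k+1}$ for some
$k\le2$. Then $V_k(x)$ is a family of subspaces of constant dimension that is
closed under differentiation, so it does not depend on $x$.

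Do this for each $i\ge1$, and then fix $y\in U$. We have arranged that
\begin{equation}\label{e-jet}
 \mbox{the derivatives of $a_i$ at $y$ of order at most two span
 $\operatorname{span}a_i(U)$}\qquad(i\ge1).
\end{equation}
Replace $\cL$ by the span of $a(U)$. We still have $\pi(K\cap\cL)\subseteq C$,
and $K\cap\cL$ now has an interior point $\bar a$ relative to $\cL$.

\emph{Step 2: the Taylor map.}
Let $a^\eps(\xi)$ be the Taylor polynomial of degree $d$ of
$\xi\mapsto a(y+\eps\xi)$ at $\xi=0$. Its coefficients lie in $\cL$. Define a
linear map $L_\eps:\R[\xi]_d^*\to\cL$ by
\[
 L_\eps z:=z(a^\eps)+\eps^{d+1/2}z(1)\,\bar a .
\]
If $z\in\inte(M_{m,d})$, then $z=\sum_j\lambda_j\delta_{\xi^j}$ for finitely
many points $\xi^j$ and weights $\lambda_j>0$. Hence
\[
 L_\eps z=\sum_j\lambda_ja(y+\eps\xi^j)
 +\eps^{d+1/2}\big(z(1)\,\bar a+O(\eps^{1/2})\big),
\]
where the error term lies in $\cL$. Since $z(1)>0$, we conclude that
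\begin{equation}\label{e-in}
 z\in\inte(M_{m,d})\quad\Longrightarrow\quad L_\eps z\in K\ \mbox{ for small }\eps.
\end{equation}

Next let $f\in\cF$, and take $\ell_\eps$ as in \eqref{e-rep}. The polynomial
$\iprod{\ell_\eps}{\pi a^\eps(\xi)}$ is the Taylor polynomial of degree $d$ of
$\eps^df(\xi)$, so it equals $\eps^df(\xi)$. As the functionals $\ell_\eps$ are
bounded,
\[
 \iprod{\ell_\eps}{\pi L_\eps z}=\eps^dz(f)+O(\eps^{d+1/2}).
\]
The left-hand side is nonnegative whenever $L_\eps z\in K$. Therefore
\begin{equation}\label{e-out}
 z(f)<0\quad\Longrightarrow\quad L_\eps z\notin K\ \mbox{ for small }\eps.
\end{equation}

\emph{Step 3: the three-dimensional factors.}
We claim that, for $i\ge1$,
\begin{equation}\label{e-small}
 Q(z)\succ0\quad\Longrightarrow\quad (L_\eps z)_i\in K_i\ \mbox{ for small }\eps.
\end{equation}
The restriction of $z$ to $\R[\xi]_2$ is interior to $M_{m,2}$, so it can be
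written as $\sum_j\lambda_j\delta_{\xi^j}$ with $\lambda_j>0$. We may assume
that no nonzero quadratic vanishes at all the $\xi^j$. Indeed, we can first
subtract small multiples of the evaluations at a finite set with this property,
and then decompose the remainder. Comparing terms of degree at most two gives
\[
 z(a_i^\eps)=\sum_j\lambda_ja_i(y+\eps\xi^j)+O(\eps^3).
\]

Let $s$ be a unit vector in $\operatorname{span}a_i(U)$ with
$\iprod{s}{a_i}\ge0$ on $U$. By \eqref{e-jet}, the second-order Taylor
polynomial of $\xi\mapsto\iprod{s}{a_i(y+\eps\xi)}$ has norm at least a positive
constant times $\eps^2$, uniformly in $s$. So its absolute value is of at least
this order at one of the points $\xi^j$. All the numbers
$\iprod{s}{a_i(y+\eps\xi^j)}$ are nonnegative. Thus there is a constant
$\gamma>0$ such that
\[
 \iprod{s}{z(a_i^\eps)}\ge\gamma\eps^2-O(\eps^3),
\]
uniformly in $s$. For small $\eps$, the bipolar theorem places $z(a_i^\eps)$ in
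the closed convex cone generated by $a_i(U)$, which lies in $K_i$. Since
$z(1)>0$ and $\bar a_i\in K_i$, this proves \eqref{e-small}.

\emph{Step 4: conclusion.}
Define $\Lambda_\eps z:=((L_\eps z)_0,\,Q(z))$. Property (1) follows from
\eqref{e-in}. For (2), suppose that $z(f)<0$. If $Q(z)$ is not positive
semidefinite, there is nothing to prove. Otherwise choose
$z'\in\inte(M_{m,d})$ so small that $(z+z')(f)<0$. Then $Q(z+z')\succ0$. By
\eqref{e-out} and \eqref{e-small}, we have $(L_\eps(z+z'))_0\notin K_0$ for
small $\eps$. By \eqref{e-in}, we have $(L_\eps z')_0\in K_0$. Hence
$(L_\eps z)_0\notin K_0$.
\end{proof}

\subsection{The main theorem}
We state the resulting criterion with some slack, which will be useful in
Section~\ref{s-other}.

\begin{prop}\label{p-criterion}
Let $(m,d)$ and $f_\eta$ be as in Proposition~\ref{p-ten}, and fix a norm on
$\R[\xi]_d$. Suppose that, for every $\tau>0$, the cone $C$ reproduces a set
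that contains a polynomial within distance $\tau$ of each $f_\eta$,
$0<\eta\le1$. Then $C$ has no admissible lift.
\end{prop}

\begin{proof}
Suppose $C$ has a lift to an admissible cone whose factor $K_0$ has a
$\vartheta$-LHSCB with negative curvature. Then $K'=K_0\oplus\SS_+^{m+1}$ has
such a barrier with parameter $\vartheta':=\vartheta+m+1$. Take
$\alpha,\beta,\nu,c$ from Proposition~\ref{p-ten}, and fix an integer
$J>500\,c^4\vartheta'^3$.

The conditions $z_j^+\in\inte(M_{m,d})$ and $z_j^-(f_{e^{-j}})<0$, for
$0\le j\le J$, are open and finite in number. So they persist when we move
$\beta$ and $\nu$ slightly into $\inte(M_{m,d})$ and redefine $z_j^\pm$ by
\eqref{e-z}. For the same reason, if $\tau$ is small, each of these $z_j^-$ is
negative on some element of the set that $C$ reproduces.

Apply Proposition~\ref{p-transfer} to this set. For small $\eps$, the linear map
$\Lambda_\eps$ sends $\alpha,\beta,\nu,z_0^+,\ldots,z_J^+$ into $K'$, and sends
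$z_0^-,\ldots,z_J^-$ outside $K'$. Thus $\Lambda_\eps\alpha$,
$\Lambda_\eps\beta$, and $\Lambda_\eps\nu$ satisfy \eqref{e-law} in $K'$ for
$j=0,\ldots,J$. This contradicts Theorem~\ref{t-obstruction}.
\end{proof}

\begin{thm}\label{t-main}
Let $m\ge1$, and let $d\ge2$ be even. The following are equivalent.
\begin{enumerate}
\item $m=1$, or $d=2$, or $(m,d)=(2,4)$.
\item $M_{m,d}$ has a semidefinite lift.
\item $M_{m,d}$ has a lift to a hyperbolicity cone.
\item $M_{m,d}$ has an admissible lift.
\end{enumerate}
Moreover, outside the Hilbert cases, no convex cone $C\subseteq M_{m,d}$ that
contains $\delta_x$ for all $x$ in a nonempty open set has an admissible lift.
\end{thm}

\begin{proof}
Hilbert's theorem gives (1)$\Rightarrow$(2), and
(2)$\Rightarrow$(3)$\Rightarrow$(4) are clear. It remains to prove the last
statement, which gives (4)$\Rightarrow$(1).

Outside the Hilbert cases we have $m\ge m_0$ and $d\ge d_0$, where $(m_0,d_0)$
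is $(3,4)$ or $(2,6)$. Choose an open ball $U\subseteq\R^{m_0}$ and a point
$\bar x\in\R^{m-m_0}$ such that $w(x):=\delta_{(x,\bar x)}$ lies in $C$ for all
$x\in U$. For $f\in P_{m_0,d_0}$ and $y\in U$, let $\ell_\eps$ be the polynomial
$\eps^{d_0}f((x-y)/\eps)$, viewed as a function of the first $m_0$ variables. It
is nonnegative, so it belongs to $C^*$. Its coefficients are bounded for
$0<\eps<1$, and it satisfies \eqref{e-rep} with exponent $d_0$. Hence $C$
reproduces $P_{m_0,d_0}$, and Proposition~\ref{p-criterion} applies.
\end{proof}

The equivalence of (1) and (2) is Scheiderer's theorem \cite{Sch}; the new
content is that (3) and (4) imply (1). In particular, $M_{3,4}$ and $M_{2,6}$
cannot be modeled exactly by any finite system of linear, second-order cone,
semidefinite, hyperbolic, power cone, and exponential cone constraints.

\section{Other cones}\label{s-other}

\subsection{Nonnegative polynomials}
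The dual of a closed cone with a semidefinite lift again has one. We know of no
such principle for hyperbolic lifts, so $P_{m,d}$ needs its own argument.

\begin{thm}\label{t-P}
If $m\ge9$ and $d\ge4$ is even, then $P_{m,d}$ has no admissible lift.
\end{thm}

\begin{proof}
We verify the hypothesis of Proposition~\ref{p-criterion} for the quartics
$f_\eta=q^2+\eta g+\eta^2$, with $g$ as in \eqref{e-g}. For $Y,Z\in\R^4$, with
coordinates indexed by $0,\ldots,3$, define the quartic form
\[
 \Psi(Y,Z):=(Y_1^2+Y_2^2+Y_3^2-Y_0^2)^2+\sum_{1\le i<j\le3}Y_i^2Z_j^2
 -\sqrt3\,Y_0Y_1Z_2Z_3+Z_0^4 .
\]
If $Y=(1,\xi)$ and $Z=sY$, then $\Psi(Y,Z)=f_{s^2}(\xi)\ge0$. By homogeneity and
continuity, $\Psi\ge0$ whenever $Y$ and $Z$ are linearly dependent. Fix
$\tau>0$. By compactness of the unit sphere, there is a $\lambda$ such that
\[
 \Psi_\tau(Y,Z):=\Psi(Y,Z)+\tau\,(|Y|^2+|Z|^2)^2
 +\lambda\,\big(|Y|^2|Z|^2-\iprod{Y}{Z}^2\big)
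\]
is nonnegative on $\R^4\oplus\R^4$.

For $x\in\R^3$, let $w(x)$ be the polynomial
\[
 (t_1,t_2,t_3,u,u')\longmapsto\Psi_\tau\big((t_1,\;x-u),\,(t_2,\;t_3x-u')\big)
\]
in the nine variables $t_1,t_2,t_3\in\R$ and $u,u'\in\R^3$. It is nonnegative
and has degree at most four, so $w(x)\in P_{m,d}$. Given $y\in\R^3$ and
$s\in(0,1]$, let $\ell_\eps$ be evaluation at $(\eps,s\eps,s,y,sy)$, with any
further variables set to zero. These functionals lie in $P_{m,d}^*$ and are
bounded. At $x=y+\eps\xi$, the arguments of $\Psi_\tau$ are $Y=\eps(1,\xi)$ and
$Z=sY$. Hence
\[
 \iprod{\ell_\eps}{w(y+\eps\xi)}
 =\eps^4\Big(f_{s^2}(\xi)+\tau(1+s^2)^2(1+|\xi|^2)^2\Big).
\]
So $P_{m,d}$ reproduces a set that approximates every $f_\eta$, $0<\eta\le1$, to
within $O(\tau)$.
\end{proof}

\subsection{Separable states}
Let $\mathrm{Sep}_{k,l}$ be the convex cone generated by the Hermitian matrices
$xx^*\otimes yy^*$ with $x\in\C^k$ and $y\in\C^l$.

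\begin{cor}
If $k,l\ge4$, then $\mathrm{Sep}_{k,l}$ has no admissible lift.
\end{cor}

\begin{proof}
A section of a cone with an admissible lift has an admissible lift. Since
$\mathrm{Sep}_{4,4}$ is a section of $\mathrm{Sep}_{k,l}$, we may take $k=l=4$.
Two real linear functionals, built from the swap operator and its partial
transpose, take the values
\[
 |x|^2|y|^2-|x^*y|^2\qquad\mbox{and}\qquad|x|^2|y|^2-|x^\top y|^2
\]
on the generators. Both values are nonnegative. For nonzero $x$ and $y$, both
vanish exactly when $x$ and $y$ are complex multiples of the same real vector.
The section on which both functionals vanish is therefore generated by the
matrices $xx^\top\otimes xx^\top$ with $x\in\R^4$. This cone is dual to the cone
of nonnegative quartic forms in four variables, so it is linearly isomorphic to
$M_{3,4}$. Now apply Theorem~\ref{t-main}.
\end{proof}

\subsection{Compact convex sets}
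For convex sets that are not cones, a lift is an affine image of an affine
section.

\begin{cor}
Outside the Hilbert cases, the compact convex semialgebraic set
$S:=\operatorname{conv}\{\delta_\xi:|\xi|\le1\}\subseteq\R[\xi]_d^*$ is not an
affine image of an affine section of an admissible cone.
\end{cor}

\begin{proof}
Suppose that $S=z_0+\pi(K\cap(u_0+\cL))$, with $\pi$ linear and $K$ admissible.
Since $S$ is bounded, $\pi$ vanishes on $K\cap\cL$. Therefore
\[
 \R_+S=\{tz_0+\pi u:(u,t)\in K\oplus\R_+,\ u-tu_0\in\cL\}.
\]
This is an admissible lift of $\R_+S$, contrary to the last statement of
Theorem~\ref{t-main}.
\end{proof}

\section{Conclusion}\label{s-concl}

Negative curvature gives primal--dual algorithms on nonsymmetric cones much of
the long-step behavior known for symmetric cones. We have shown that it is a
restriction on what can be modeled, and that auxiliary variables do not remove
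the restriction. For moment cones, passing from semidefinite cones to
hyperbolicity cones, or to all definable cones with negative-curvature barriers,
gains nothing: a lift exists exactly in the Hilbert cases. Algorithms meant to
cover all convex semialgebraic cones must therefore work with barriers that lack
this property.

Our results leave the following problems open.
\begin{enumerate}
\item Can the definability assumption be dropped? We use it only to find a
smooth section in Lemma~\ref{l-section}. It holds automatically for
hyperbolicity cones, but a general cone with a negative-curvature barrier need
not be definable.
\item Do $P_{3,4}$ and $P_{2,6}$ have hyperbolic lifts? Theorem~\ref{t-P} does
not cover them. The answer is no if the class of closed cones with hyperbolic
lifts is closed under duality.
\item Do the copositive and completely positive cones have hyperbolic lifts?
Semidefinite lifts are excluded, for matrices of order at least five, by
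\cite{BKT}.
\item Does the cut polytope have hyperbolic lifts of polynomial dimension and
degree? Our argument gives no lower bound on the size of a lift that exists.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BKT} M.~Bodirsky, M.~Kummer, and A.~Thom.
Spectrahedral shadows and completely positive maps on real closed fields.
arXiv:2206.06312, 2022.

\bibitem{CL} M.-D.~Choi and T.-Y.~Lam.
Extremal positive semidefinite forms.
\emph{Math. Ann.}, 231:1--18, 1977.

\bibitem{DTV} J.~Dahl, L.~Tun\c{c}el, and L.~Vandenberghe.
New complexity bounds for primal--dual interior-point algorithms in conic
optimization. arXiv:2509.10263, 2025.

\bibitem{vdD} L.~van den Dries.
\emph{Tame Topology and O-minimal Structures}.
Cambridge University Press, 1998.

\bibitem{Faw} H.~Fawzi.
The set of separable states has no finite semidefinite representation except in
dimension $3\times2$. \emph{Comm. Math. Phys.}, 386:1319--1335, 2021.

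\bibitem{FGPST} H.~Fawzi, J.~Gouveia, P.~A.~Parrilo, J.~Saunderson, and
R.~R.~Thomas. Lifting for simplicity: concise descriptions of convex sets.
\emph{SIAM Rev.}, 64:866--918, 2022.

\bibitem{Guler} O.~G\"uler.
Hyperbolic polynomials and interior point methods for convex programming.
\emph{Math. Oper. Res.}, 22:350--377, 1997.

\bibitem{HN} J.~W.~Helton and J.~Nie.
Sufficient and necessary conditions for semidefinite representability of convex
hulls and sets. \emph{SIAM J. Optim.}, 20:759--791, 2009.

\bibitem{Hil} D.~Hilbert.
\"Uber die Darstellung definiter Formen als Summe von Formenquadraten.
\emph{Math. Ann.}, 32:342--350, 1888.

\bibitem{MT} T.~Myklebust and L.~Tun\c{c}el.
Interior-point algorithms for convex optimization based on primal-dual metrics.
arXiv:1411.2129, 2014.

\bibitem{Nem} A.~Nemirovski.
Advances in convex optimization: conic programming.
In \emph{Proceedings of the International Congress of Mathematicians, Madrid
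2006}, vol.~I, pages 413--444. European Mathematical Society, 2007.

\bibitem{NN} Yu.~Nesterov and A.~Nemirovskii.
\emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.

\bibitem{NT97} Yu.~Nesterov and M.~J.~Todd.
Self-scaled barriers and interior-point methods for convex programming.
\emph{Math. Oper. Res.}, 22:1--42, 1997.

\bibitem{NT16} Yu.~Nesterov and L.~Tun\c{c}el.
Local superlinear convergence of polynomial-time interior-point methods for
hyperbolicity cone optimization problems.
\emph{SIAM J. Optim.}, 26:139--170, 2016.

\bibitem{OAI} OpenAI.
A nonspectrahedral hyperbolicity cone.
Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{Ren} J.~Renegar.
Hyperbolic programs, and their derivative relaxations.
\emph{Found. Comput. Math.}, 6:59--79, 2006.

\bibitem{Sau19} J.~Saunderson.
Certifying polynomial nonnegativity via hyperbolic optimization.
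\emph{SIAM J. Appl. Algebra Geom.}, 3:661--690, 2019.

\bibitem{Sau20} J.~Saunderson.
Limitations on the expressive power of convex cones without long chains of
faces. \emph{SIAM J. Optim.}, 30:1033--1047, 2020.

\bibitem{Sch} C.~Scheiderer.
Spectrahedral shadows.
\emph{SIAM J. Appl. Algebra Geom.}, 2:26--44, 2018.

\bibitem{Wil} A.~J.~Wilkie.
Model completeness results for expansions of the ordered field of real numbers
by restricted Pfaffian functions and the exponential function.
\emph{J. Amer. Math. Soc.}, 9:1051--1094, 1996.

\end{thebibliography}
\end{document}
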